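\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\def\Q{\mathbb Q}
\def\M{\mathcal M}
\def\oM{\overline{\mathcal M}}
\def\PP{\mathcal P}
\def\NN{\mathcal N}
\def\II{\mathcal I}
\def\BB{\mathcal B}
\def\HH{\mathcal H}
\def\sa{\mathsf a}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\wt{\widetilde}
\def\wh{\widehat}
\DeclareMathOperator{\Ev}{Ev}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\Res}{Res}

\title{\bf Tautological relations on $\M_{g,n}$ in degrees at least $2g/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
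\maketitle

\begin{abstract}
We determine all relations among $\psi$ and $\kappa$ classes on $\M_{g,n}$ in every degree $d\ge 2g/3$, in cohomology and in the Chow ring. A polynomial vanishes exactly when an explicit list of $\la_g\la_{g-1}$ integrals vanishes, and these conditions are independent. For $d\ge g$ the list is empty, which is Ionel's vanishing theorem. For $n=0$ it follows that Faber's pairing $R^k(\M_g)\times R^{g-2-k}(\M_g)\to\Q$ is perfect for $k\le g/3-1$. The proof rests on a basis adapted to the 3-spin relations.
\end{abstract}

\bigskip

Fix $g\ge2$ and $n\ge0$. The moduli space $\oM_{g,n}$ of stable curves carries the descendant classes $\psi_i$ and the classes $\kappa_a=\pi_*(\psi_{n+1}^{a+1})$, where $\pi$ forgets a marked point. Let $\PP_n=\Q[\psi_1,\dots,\psi_n,\kappa_1,\kappa_2,\dots]$ be the graded ring of formal polynomials in these classes. We write $R^d(\M_{g,n})$ for the image of its degree $d$ part $\PP_n^d$ in the Chow group $A^d(\M_{g,n})$. All coefficients are rational. By a \emph{tautological boundary class} we mean a sum of pushforwards of tautological classes under the gluing maps.

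Extending a theorem of Looijenga \cite{L}, Ionel \cite{I} proved that every element of $\PP_n^d$ vanishes in $H^*(\M_{g,n})$ if $d\ge g$, or if $d\ge g-1$ and $n=0$. Graber and Vakil \cite{GV} lifted this to the Chow ring, and Faber and Pandharipande \cite{FP} showed that such polynomials are tautological boundary classes. Effective versions are in \cite{CGJZ,CJWZ,JW}.

In lower degrees one has to ask \emph{which} polynomials vanish. For the top nonzero degree the answer is due to Looijenga and Faber when $n\le1$, and to Buryak, Shadrin and Zvonkine \cite{BSZ} in general. For the next degrees and arbitrary genus, the best results we know are the upper bounds of Pandharipande, Pixton and Zvonkine \cite{PPZ2} and of Kramer, Labib, Lewanski and Shadrin \cite{KLLS}. For instance \cite{PPZ2} gives $\dim R^{g-3}(\M_g)\le 1+\lfloor (g-3)/2\rfloor$, where the expected value is 1.

We answer the question down to degree $2g/3$. Let $J_n\subset\PP_n$ be the ideal generated by the monomials $\prod_{j\ne i}\psi_j$, $1\le i\le n$, and put $J_0=\PP_0$. For $Q\in J_n$ the class $Q\la_g\la_{g-1}$ pulls back to zero under every gluing map \cite[Section 2]{BSZ}. So there is a pairing
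\begin{equation}\label{pair}
R^d(\M_{g,n})\times J_n^{\,g-2+n-d}\longrightarrow\Q,\qquad
\langle P,Q\rangle=\int_{\oM_{g,n}}PQ\,\la_g\la_{g-1}.
\end{equation}
Its second factor is a space of formal polynomials, and its values are given by the closed formula \eqref{faber} below.

\begin{theorem}\label{T.main}
Let $g\ge2$ and $d\ge 2g/3$ (or $d\ge 2g/3-1$ when $n=0$). Then the pairing \eqref{pair} is perfect. Moreover, the following conditions on $P\in\PP_n^d$ are equivalent:
\begin{enumerate}
\item[(a)] $P$ is a tautological boundary class in $A^d(\oM_{g,n})$;
\item[(b)] $P$ vanishes in $A^d(\M_{g,n})$;
\item[(c)] $P$ vanishes in $H^{2d}(\M_{g,n})$;
\item[(d)] $\langle P,Q\rangle=0$ for all $Q\in J_n^{\,g-2+n-d}$.
\end{enumerate}
\end{theorem}

In Ionel's range the space of test classes $Q$ is zero, so condition (d) is automatic. For $d=g-1$ it has dimension $n$, as in \cite{BSZ}. Counting the monomials of $J_n$ gives all the dimensions.

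\begin{cor}
In the range of Theorem \ref{T.main}, $\dim R^d(\M_{g,n})$ is the coefficient of $t^{g-1-d}$ in
\[
\frac{n-(n-1)t}{(1-t)^n}\prod_{i\ge1}\frac1{1-t^i}.
\]
In particular, for $0\le k\le g/3-1$ the dimension of $R^{g-2-k}(\M_g)$ is the number of partitions of $k$, and Faber's pairing $R^k(\M_g)\times R^{g-2-k}(\M_g)\to\Q$ is perfect.
\end{cor}

For example, $\dim R^{g-3}(\M_g)=1$ and $\dim R^{g-2}(\M_{g,n})=n^2+1$ for all $g\ge6$. The theorem also proves the generalized perfect pairing conjecture of \cite{BSZ} for classes of degree at least $2g/3$. For $d>2g/3$ we show in Theorem \ref{T.spin} that the 3-spin relations span all relations. When $n=0$ this is the Faber--Zagier conjecture of \cite{PP} in these degrees.

Some restriction on $d$ is necessary, since Pixton \cite{P2} has shown that Faber's Gorenstein conjecture \cite{F} fails in $R^{12}(\M_{25})$. For the perfectness of \eqref{pair}, our range is within one degree of the best possible for every $g$ and $n$ (Proposition \ref{P.sharp}). For $n\ge2$ it is exactly optimal unless $g\equiv2\bmod 3$. We do not decide the remaining degree, which for $n\ge2$ is $d=(2g-1)/3$.

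\medskip

The geometric input consists of Faber's intersection formula and the 3-spin relations, conjectured by Pixton and proved in \cite{PPZ1,J}. In Section 1 we view $\PP_n$ as a space of functions in which the integrals \eqref{pair} are Taylor coefficients along a curve. The 3-spin relations become algebraic along this curve. We use this to build a basis compatible with three filtrations at once: the degree, the order of vanishing along the curve, and the weight that governs the relations. In Section 2 the leading term of a relation is computed by one residue, and the theorem is reduced to a question about rational functions of one variable.

Using spin relations to bound these groups is the approach of \cite{PPZ2,KLLS}, and the test classes are those of \cite{BSZ}. The trigonometric form of the hypergeometric series is classical. Its use here should be compared with the proof, by Faber--Zagier and by Pixton \cite[Section 3]{P1}, that the Faber--Zagier relations are compatible with Faber's formula.

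\section{A basis adapted to the 3-spin relations}

Put $N=2g-2+n$ and $(a)_m=\Gamma(a+m)/\Gamma(a)$. For $k_i\ge0$ let $\kappa_{k_1,\dots,k_s}$ be the pushforward of $\psi_{n+1}^{k_1+1}\cdots\psi_{n+s}^{k_s+1}$ to $\oM_{g,n}$. By \cite{AC} it is the polynomial in $\kappa$ classes determined by $\kappa_0=N$ and
\begin{equation}\label{rec}
\kappa_{k_1,\dots,k_s,k}=\kappa_k\,\kappa_{k_1,\dots,k_s}+\sum_{j}\kappa_{k_1,\dots,k_j+k,\dots,k_s}.
\end{equation}
Introduce variables $\xi_k$ of degree $k\ge0$ and $z_1,\dots,z_n$ of degree 1, and identify
\begin{equation}\label{ident}
\frac{1}{(N)_s}\,\kappa_{k_1,\dots,k_s}\,\psi_1^{a_1}\cdots\psi_n^{a_n}
\qquad\mbox{with}\qquad
\xi_0^{-N-s}\,\xi_{k_1}\cdots\xi_{k_s}\,z_1^{a_1}\cdots z_n^{a_n}.
\end{equation}
By \eqref{rec} this is consistent when some $k_i=0$. It identifies $\PP_n$, as a graded vector space, with $\xi_0^{-N}\Q[\xi_1/\xi_0,\xi_2/\xi_0,\dots,z_1,\dots,z_n]$. (Products of functions of the $\xi_k$ do not correspond to products of $\kappa$ classes.) Let $\wh\PP_n$ be the completion with respect to degree. For $u\in\wh\PP_n$ we write $[u]_d$ for the degree $d$ part. The \emph{order} of $u$ is the least $d$ with $[u]_d\ne0$. For a series $h=\sum a_kz^k$ put $\xi(h)=\sum a_k\xi_k$.

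Define series $h_0,h_1,h_2,\dots$ by
\[
h_{2b}=z^b\sum_{m\ge0}\frac{(1/6)_m(5/6)_m}{m!}z^m,\qquad
h_{2b+1}=z^b\sum_{m\ge0}\frac{(-1/6)_m(7/6)_m}{m!}z^m,
\]
and let $V$ be their span. Set $\NN_n=\Q[y_1,y_2,\dots]\otimes V^{\otimes n}$ and $c=y_1$. We regard elements of $\NN_n$ as elements of $\wh\PP_n$ through
\[
f(y_1,y_2,\dots)\,h_{j_1}\otimes\dots\otimes h_{j_n}\longmapsto
\xi(h_0)^{-N}f\Big(\frac{\xi(h_1)}{\xi(h_0)},\frac{\xi(h_2)}{\xi(h_0)},\dots\Big)\prod_i h_{j_i}(z_i).
\]

\begin{defn}
Give $y_j$ and $h_j$ the size $W_j=\lfloor 3j/2\rfloor$, and let sizes add in products. An element of $\NN_n$ has \emph{weight} $W$ if it is a linear combination of monomials of sizes $W,W-2,W-4,\dots$. Likewise a polynomial in one variable has weight $W$ if only the exponents $W,W-2,\dots$ occur. We denote by $\NN_n(o,k)$ the space of elements of order at least $o$ and weight $2o-k$.
\end{defn}

We quote two results. The first is the family of 3-spin relations. Let $\BB_n^d\subset\PP_n^d$ be the space of polynomials that are tautological boundary classes in $A^d(\oM_{g,n})$. Then
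\begin{equation}\label{spin}
\II_n^d:=\big\{\,[u]_d \;:\; u\in\NN_n \mbox{ has weight } 3d-g-1\,\big\}\ \subset\ \BB_n^d .
\end{equation}
This is \cite[Theorem 5]{PPZ2} for $r=3$, with its variable $T$ equal to $-4z$. Under \eqref{ident}, the sum over additional points that appears there becomes
\[
\sum_m \frac{(N)_{s+m}}{m!}\,\xi_0^{-N-s-m}\,\xi(1-h_0)^m=(N)_s\,\xi(h_0)^{-N-s}.
\]
These polynomials are the interior terms of pushforwards of $\psi$-multiples of Pixton's relations \cite{PPZ1}, which hold in the Chow ring by \cite{J}. Hence they lie in $\BB_n^d$.

The second is Faber's formula \cite{F,GP,G}, in the form given in \cite[Section 2]{BSZ}. Suppose that $l_1+\dots+l_m=g-2$, that $l_i\ge-1$, and that at most one $l_i$ equals $-1$. Then
\begin{equation}\label{faber}
\int_{\oM_{g,m}}\psi_1^{l_1+1}\cdots\psi_m^{l_m+1}\la_g\la_{g-1}=A_g\,\frac{(2g-3+m)!}{\prod_i(3/2)_{l_i}},
\end{equation}
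where $A_g\ne0$ depends only on $g$.

\medskip

We now place these integrals in a larger family of linear forms. Take variables $t_l$ for nonzero integers $l$, put $t_0=1$, and let $E$ be the vector space with basis $e_l$, $l\in\mathbb Z$. Set
\[
\wt G=\Q[t_l]\otimes E^{\otimes n},\qquad G=\wt G/(t_{-1}).
\]
A monomial has \emph{type} $(a,b)$ if its negative indices add up to $-a$ and its positive indices add up to $b$. Its \emph{depth} is $a+b$. We write $G_{a,b}$ and $G_k$ for the parts of given type and depth. They are finite dimensional. Let $\sa$ be the operator that multiplies $G_{a,b}$ by $a$.

Define linear maps $X_l:\Q[[z]]\to\Q[[x]]$ by $X_l(z^k)=x^k/(3/2)_{k+l}$. In an element of $\wh\PP_n$ make the substitution
\begin{equation}\label{subst}
\xi(h)\mapsto\sum_l t_l\,X_lh,\qquad h(z_i)\mapsto\sum_l (X_lh)\,e_l\quad\mbox{in the $i$-th factor } E,
\end{equation}
set $t_{-1}=0$ and expand in the $t_l$. The part of depth $k$ defines a map $\Ev_k:\wh\PP_n\to G_k[[x]]$. For $P\in\PP_n^d$ we have $\Ev_k(P)=x^d\eps_k(P)$ with $\eps_k(P)\in G_k$. Thus $\eps_k([u]_d)$ is the coefficient of $x^d$ in $\Ev_k(u)$. For a given degree $d$ we always write
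\[
K=g-d,\qquad \eps=\sum_{k\le K}\eps_k:\PP_n^d\to G_{\le K},\qquad \HH=G_{0,K-2}\oplus G_{1,K-1}.
\]

\begin{lemma}\label{L.hodge}
The space $J_n^{K-2+n}$ has a basis, indexed by the monomials of $\HH$, such that the pairing of $P\in\PP_n^d$ with a basis element is the coefficient of the corresponding monomial in $\eps(P)$.
\end{lemma}

\begin{proof}
Since $t_{-1}=0$, the monomials of $\HH$ are the $t_\nu\, e_{l_1}\otimes\dots\otimes e_{l_n}$, where $t_\nu=\prod t_{\nu_j}$ for a partition $\nu$, all $l_i\ge-1$, at most one $l_i$ equals $-1$, and $|\nu|+\sum l_i=K-2$. Write $\log\sum_{l\ge0}t_lz^l=\sum_{k\ge1} s_kz^k$ and
\[
\exp\Big(-\sum_k s_k\kappa_k\Big)=\sum_\nu t_\nu\, Q_\nu .
\]
The change of variables from $t$ to $s$ is invertible, so the $Q_\nu$ form a homogeneous basis of $\Q[\kappa_1,\kappa_2,\dots]$. Hence the $Q_\nu\prod\psi_i^{l_i+1}$ form a basis of $J_n^{K-2+n}$.

By \eqref{rec} and \eqref{ident}, multiplication by $\kappa_k$ is the derivation $-\sum_j\xi_{j+k}\,\partial/\partial\xi_j$. So multiplication by $\sum t_\nu Q_\nu$ is the substitution $\xi_j\mapsto\sum_{l\ge0}t_l\xi_{j+l}$. By \eqref{faber}, integration against $\prod\psi_i^{l_i+1}\la_g\la_{g-1}$ is, in the complementary degree, $A_g(N-1)!$ times the substitution $\xi_k\mapsto1/(3/2)_k$, $z_i^a\mapsto 1/(3/2)_{a+l_i}$. Composing the two substitutions and rescaling the basis proves the lemma.
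\end{proof}

The series $X_lh_j$ become algebraic after a change of variable. Put $x=\sin^2(3\theta/2)$, $w=\cos\theta$ and
\[
q=\frac94(1-w^2),\qquad \chi=\frac{2(1+2w)^2}{9(1+w)},\qquad \eta=\frac{3\chi^2}{4w^2-1}.
\]
Then $\Q[[x]]=\Q[[w-1]]$, and
\begin{equation}\label{xw}
x=q\chi,\qquad dx=-\tfrac92\,\chi^2\eta^{-1}dw,\qquad \chi(1)=\eta(1)=1,\qquad \chi'(1)=\tfrac56,\qquad \eta'(1)=-1 .
\end{equation}
Write $\wt h=x^{1/2}X_0h$, so that $\wt{zh}=\int_0\wt h\,dx$. The identity ${}_2F_1(\frac{1-a}2,\frac{1+a}2;\frac32;\sin^2\phi)=\frac{\sin a\phi}{a\sin\phi}$ with $a=2/3$ and $a=4/3$ gives
\[
\wt h_0=\tfrac32\sin\theta=q^{1/2},\qquad \wt h_1=\tfrac34\sin2\theta=wq^{1/2}.
\]
For $k$ prime to 3 we have
\[
\int_0\sin k\theta\,dx=\frac34\Big(\frac{\sin(k-3)\theta}{k-3}-\frac{\sin(k+3)\theta}{k+3}\Big).
\]
The numbers $W_j+1$ are exactly the positive integers prime to 3. By induction, $\wt h_j$ is a combination of the $\sin(W_i+1)\theta$ with $i\le j$ and $W_i\equiv W_j\bmod2$, and the term $i=j$ occurs. This has two consequences. First, $q^{-1/2}\wt h_j$ is a polynomial in $w$ of weight $W_j$. Second, by the Vandermonde determinant for the Taylor coefficients of the sines,
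\begin{equation}\label{pade}
h_0,\dots,h_j\ \mbox{ form a basis of }\ \Q[[z]]/(z^{j+1}).
\end{equation}

For $l\ge0$ we have $X_lh=x^{-l-1/2}\,\wt{z^lh}$ and $X_{-l}h=x^{l-1/2}\partial_x^l\wt h$. We compare these operators with
\[
D_lh=q^{-l-1/2}\,\wt{z^lh},\qquad D_{-l}h=q^{l-1/2}\big(-\tfrac29\partial_w\big)^l\,\wt h .
\]
By \eqref{xw} and the chain rule, there are series $f_{lm}\in\Q[[x]]$ with
\begin{equation}\label{frames}
\chi^{1/2}X_l=\chi^{-l}D_l,\qquad
\chi^{1/2}X_{-l}=\chi^{-l}\eta^lD_{-l}+\sum_{0<m<l}f_{lm}D_{-m}\qquad(l\ge0).
\end{equation}
For every integer $l$, the operator $D_l$ maps $z^k\Q[[z]]$ into $x^k\Q[[x]]$, and $D_lh_j$ is a polynomial in $w$ of weight $W_j+|l|$. For $l\le0$ the last claim follows by differentiation. For $l>0$, the polynomial $q^{-1/2}\wt{z^lh_j}$ has weight $W_j+3l$ and vanishes to order $l$ at $w=1$, so by parity it is divisible by $q^l$.

Define $\ev_k:\wh\PP_n\to\wt G_k[[x]]$ like $\Ev_k$, but with $D_l$ in place of $X_l$ in \eqref{subst}, and keeping $t_{-1}$. The next lemma says that high order and low weight force high depth.

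\begin{lemma}\label{L.key}
Suppose $u\in\NN_n$ has weight $W$ and order at least $o$. Then $\ev_m(u)$ is $q^o$ times a polynomial in $w$ of weight $W+m-2o$.

In particular, let $u\in\NN_n(o,k)$. Then $\ev_m(u)=0$ for $m<k$, and $q^{-o}\ev_k(u)$ is a constant. Call its image $\si(u)\in G_k$ the \emph{symbol} of $u$. For any power series $p$ in $c-1$ we have $\Ev_m(p(c)u)=0$ for $m<k$, and
\begin{equation}\label{lead}
\Ev_k\big(p(c)u\big)=p(w)\,q^o\,\chi^{g-1-k}\,\eta^{\sa}\,\si(u).
\end{equation}
\end{lemma}

\begin{proof}
We have $D_0h_0=1$, and $D_lh_j$ has weight $W_j+|l|$. So $\ev_m(u)$ is a polynomial in $w$ of weight $W+m$. It vanishes to order $o$ at $w=1$, and by parity also at $w=-1$. This proves the claims about $\ev$.

By \eqref{frames}, $\Ev$ is obtained from $\ev$ as follows. One multiplies by $\chi^{(N-n)/2}=\chi^{g-1}$. One then replaces each $t_l$ and $e_l$ by $\chi^{-|l|}\eta^{\sa}$ times itself plus terms of greater depth, and sets $t_{-1}=0$. The factor $c=\xi(h_1)/\xi(h_0)$ goes to $w$ plus terms of positive depth. This gives \eqref{lead}.
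\end{proof}

Symbols are multiplicative under the products $\NN_n(o,k)\times\NN_{n'}(o',k')\to\NN_{n+n'}(o+o',k+k')$. The element $q(c)=\frac94(1-c^2)$ lies in $\NN_0(1,0)$ and has symbol 1. By \eqref{lead} we also have $\si(u)=\eps_k([u]_o)$.

\begin{lemma}\label{L.linear}
Let $v\in\NN_1(o,k)$, and let $v^{(l)}$ be the coefficient of the monomial $e_l$ in $\eps_{|l|}([v]_o)$. Then $v^{(l)}=f_v(l)/(3/2)_{l+o}$, where $f_v$ is a polynomial of degree at most $o$ that vanishes at the integers $l$ with $|l|<k$. The value $f_v(-o-\frac12)$ is the coefficient of $\xi_0^{-N}z_1^o$ in $v$.
\end{lemma}

\begin{proof}
Let $\sum_{a\le o}\beta_az_1^a$ be the value of $[v]_o$ at $\xi_j=1/(3/2)_j$. Then $v^{(l)}=\sum_a\beta_a/(3/2)_{l+a}$, so
\[
f_v(l)=\sum_{a\le o}\beta_a\,(l+a+\tfrac32)(l+a+\tfrac52)\cdots(l+o+\tfrac12),
\]
where the product is empty for $a=o$. The vanishing for $|l|<k$ follows from Lemma \ref{L.key}.
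\end{proof}

Let $\nabla:\NN_0\to\NN_1$ be the derivation with $\nabla y_j=h_j-y_jh_0$. On a polynomial in the $y_j=\xi(h_j)/\xi(h_0)$ it acts as $\xi(h_0)\sum_a z_1^a\,\partial/\partial\xi_a$. Hence it maps $\NN_0(o,k)$ into $\NN_1(o,k)$. We will also use the following elementary fact several times.

\begin{itemize}
\item[($*$)] Modulo $(w-1)^m$, a power series in $w-1$ is congruent to a polynomial in $w$ of degree less than $2m$ and of any prescribed parity.
\end{itemize}

\begin{prop}\label{P.basis}
For each $j\ge2$ there is an element $u_j\in y_j+\Q[y_1,\dots,y_{j-1}]$ lying in $\NN_0(j,\lceil j/2\rceil)$. Put $v_0=h_0$, $v_1=\nabla c$, and $v_j=\nabla u_j$ for $j\ge2$. For $\alpha=(\mu;j_1,\dots,j_n)$, where $\mu$ is a partition into parts at least 2 and $j_i\ge0$, let
\[
b_\alpha=\prod_i u_{\mu_i}\cdot v_{j_1}\otimes\dots\otimes v_{j_n}\ \in\ \NN_n(|\alpha|,\delta(\alpha)).
\]
Here $|\alpha|$ is the sum of the entries $j$ of $\alpha$, and $\delta(\alpha)$ is the sum of the numbers $\lceil j/2\rceil$. Then:
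\begin{enumerate}
\item[(i)] the elements $[(c-1)^{d-|\alpha|}b_\alpha]_d$ with $|\alpha|\le d$ form a basis of $\PP_n^d$;
\item[(ii)] the symbols $\si(b_\alpha)$ with $\delta(\alpha)=k$ form a basis of $G_k$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} Suppose $u_2,\dots,u_j$ have been constructed. We determine the linear parts of their leading forms and of their symbols.

Let $1\le i\le j$. Setting $\xi_0=1$ and $\xi_1=\xi_2=\dots=0$ turns $v_i$ into $h_i$ plus a combination of $h_0,\dots,h_{i-1}$. This series is divisible by $z^i$, and by \eqref{pade} it is not divisible by $z^{i+1}$. Therefore the term $z_1^i$ occurs in $v_i$. Equivalently, the term $\xi_i/\xi_0$ occurs in $u_i$ (in $c$ when $i=1$).

Now apply Lemma \ref{L.linear}, and put $\omega_m(l)=\prod_{|r|<m}(l-r)$. For $v_{2m-1}$ the polynomial $f_v$ is a nonzero multiple of $\omega_m$. As $\omega_m$ is odd, up to a nonzero factor we get
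\begin{equation}\label{odd}
\si(v_{2m-1})\equiv e_m-C_m\,e_{-m},\qquad C_m=\frac{(3/2)_{3m-1}}{(3/2)_{m-1}},
\end{equation}
modulo the variables $t_l$, $l\ne0$. For $v_{2m}$ we have $f_v=\omega_mL$, where $\deg L\le1$ and $L(-2m-\frac12)\ne0$. The ratio $v_{2m}^{(l)}/v_{2m-1}^{(l)}$ is thus proportional to $L(l)/(l+2m+\frac12)$. This is a nonconstant fractional linear function, so it takes different values at $l=m$ and $l=-m$. Hence, modulo the $t_l$, the symbols of $v_{2m-1}$ and $v_{2m}$ form a basis of the span of $e_m$ and $e_{-m}$.

For $i\ge2$ the leading form of $u_i$ vanishes at $\xi_a=1/(3/2)_a$, by Lemma \ref{L.key}. By the chain rule, the linear part of $\si(u_i)$ is obtained from the $t$-free part of $\si(v_i)$ by replacing $e_l$ with $t_l$. The case $i=2$ needs a separate check, because $t_{-1}=0$. The leading form of $u_2$ must be a nonzero multiple of $(\xi_0\xi_2-\frac35\xi_1^2)/\xi_0^2$, and for this form the coefficient of $t_1$ is $64/1575\ne0$. So the linear parts of $\si(u_2),\dots,\si(u_j)$ are linearly independent. In particular these symbols are algebraically independent.

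\emph{Step 2.} We construct $u_j$, given $u_2,\dots,u_{j-1}$. By Step 1, the leading forms of $c-1,u_2,\dots,u_{j-1}$ generate $\Q[\xi_1/\xi_0,\xi_2/\xi_0,\dots]$ in degrees less than $j$. So there are polynomials $p_\mu$ such that
\[
u_j=y_j-\sum_{|\mu|<j}p_\mu(c)\,b_\mu,\qquad b_\mu=\prod_i u_{\mu_i},
\]
has order at least $j$. Only the class of $p_\mu$ modulo $(c-1)^{j-|\mu|}$ matters. By ($*$) we may assume that $\deg p_\mu<2(j-|\mu|)$ and that each term has the parity of $W_j$. It remains to show that $u_j$ has weight $W_j=2j-\lceil j/2\rceil$.

A nonzero term $p_\mu(c)b_\mu$ has weight
\[
W(\mu)=\deg p_\mu+2|\mu|-\delta(\mu)<2j-\delta(\mu).
\]
Suppose that $W=\max W(\mu)$ exceeds $W_j$. Let $k$ be the least value of $\delta(\mu)$ among the $\mu$ with $W(\mu)=W$. Then $u_j$ has weight $W$ and $k<2j-W$, so $\ev_k(u_j)=0$ by Lemma \ref{L.key}.

Consider the coefficient of $w^{W+k}$ in $\ev_k(u_j)$, with $t_{-1}=0$. Terms of weight $W-2$, including $y_j$, contribute nothing. Neither do terms with $\delta(\mu)>k$. Each remaining term contributes the leading coefficient of $-p_\mu(w)q^{|\mu|}\si(b_\mu)$. This is a nontrivial linear relation among the $\si(b_\mu)$, which contradicts Step 1. Hence $W\le W_j$.

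\emph{Step 3.} Step 1 now applies to all $j$. The leading forms of $c-1,u_2,u_3,\dots$ freely generate $\Q[\xi_1/\xi_0,\xi_2/\xi_0,\dots]$, and those of the $v_j$ are triangular with respect to the powers of $z_1$. This gives (i). Likewise the $\si(u_j)$ freely generate $\Q[t_l:l\neq0,-1]$, and the $\si(v_j)$ are a basis of the free module on the $e_l$ over this ring. This gives (ii).
\end{proof}

Since $|\alpha|\le2\delta(\alpha)$, the elements $q(c)^{2k-|\alpha|}b_\alpha$ with $\delta(\alpha)=k$ show that
\begin{equation}\label{onto}
\si:\NN_n(2k,k)\to G_k\quad\mbox{is surjective.}
\end{equation}
This is where the bound $2g/3$ comes from: the inequality $d\ge2K$ is the same as $3d\ge2g$.

\section{Polynomials of degree at least $2g/3$}

We begin with the degrees strictly above $2g/3$, where the leading terms of the 3-spin relations are enough.

\begin{theorem}\label{T.spin}
If $d>2g/3$, then $\II_n^d=\BB_n^d$, and the pairing between $\PP_n^d/\II_n^d$ and $J_n^{\,g-2+n-d}$ is perfect.
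\end{theorem}

\begin{proof}
Here $d>2K$. By Proposition \ref{P.deep} below, $\eps$ identifies $\PP_n^d/\II_n^d$ with a quotient of $G_{\le K}$. By Proposition \ref{P.symbols} and descending induction on depth, this quotient is spanned by $\HH$. On the other hand, the integrals $\langle\,\cdot\,,Q\rangle$ vanish on $\BB_n^d\supset\II_n^d$. By Lemma \ref{L.hodge} and the surjectivity of $\eps$, they give $\dim\HH=\dim J_n^{K-2+n}$ independent linear forms.
\end{proof}

\begin{prop}\label{P.deep}
For every $d$, the kernel of $\eps:\PP_n^d\to G_{\le K}$ is contained in $\II_n^d$. If $d\ge2K$, then $\eps$ is surjective.
\end{prop}

\begin{proof}
Let $\eps(P)=0$ with $P\neq0$. By Proposition \ref{P.basis}(i) we can write $P=\sum p_\alpha(c)b_\alpha$ in $\wh\PP_n$, with power series $p_\alpha$ in $c-1$. Let $k$ be the least $\delta(\alpha)$ with $p_\alpha\ne0$. By \eqref{lead} and Proposition \ref{P.basis}(ii) we have $\Ev_k(P)\ne0$. So $k\ge K+1$.

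Discard the terms with $|\alpha|>d$. Using ($*$), replace each remaining $p_\alpha$ by a polynomial of degree at most $2(d-|\alpha|)+1$ congruent to it modulo $(c-1)^{d-|\alpha|+1}$. Choose its parity so that $p_\alpha(c)b_\alpha$ has the parity of $3d-g-1$. The resulting $u\in\NN_n$ satisfies $[u]_d=P$. Its monomials have size at most $2d+1-k\le 3d-g$, so by parity $u$ has weight $3d-g-1$. Thus $P\in\II_n^d$.

Now let $d\ge 2K$, $k\le K$ and $u\in\NN_n(2k,k)$. By \eqref{lead}, $\eps([q(c)^{d-2k}u]_d)$ equals $\si(u)$ plus terms of greater depth. Surjectivity follows from \eqref{onto}.
\end{proof}

\begin{ex}
For $d>g$ the target of $\eps$ is zero, so every polynomial vanishes. The proposition also applies far below degree $g$. Under \eqref{subst}, the difference $z_1-z_2$ has no term $e_0\otimes e_0$. Hence $\prod_{i=1}^k(\psi_{2i-1}-\psi_{2i})$ has no terms of depth less than $k$, and it vanishes on $\M_{g,2k}$ as soon as $2k>g$.
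\end{ex}

\begin{lemma}\label{L.res}
Let $T\ge1$, $j\ge0$ and $\varphi\in\Q[[w-1]]$. Suppose that $\Res_{w=1}q^{-T}p\,\varphi\,dw=0$ for all polynomials $p$ of weight $2T-j-3$. Then $\varphi$ is congruent modulo $(w-1)^T$ to a polynomial of weight $j$.
\end{lemma}

\begin{proof}
By ($*$), $\varphi$ is congruent to a polynomial $f$ of the parity of $j$ with $\deg f<2T$. If $\deg f\ge j+2$, then $p=w^{2T-1-\deg f}$ has weight $2T-j-3$. The form $q^{-T}pf\,dw$ is invariant under $w\mapsto-w$ and has a simple pole at infinity. So its residues at $1$ and $-1$ are equal and nonzero, a contradiction.
\end{proof}

\begin{prop}\label{P.symbols}
Let $d\ge2K$ and $k=a+b\le K$, with $k<K$ if $d=2K$. Suppose that $(a,b)$ is neither $(0,K-2)$ nor $(1,K-1)$. Then for each $\gamma\in G_{a,b}$ there is $P\in\II_n^d$ such that $\eps(P)$ equals $\gamma$ plus terms of greater depth.
\end{prop}

\begin{proof}
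Choose $u\in\NN_n(2k,k)$ with $\si(u)=\gamma$. Put $j=K-k$ and $T=d-2k+1$. The hypotheses give $T\ge2j+1$ and $T\ge2$. If $p$ has weight $2T-j-3$, then $p(c)u$ has weight $3d-g-1$, so $P=[p(c)u]_d$ lies in $\II_n^d$. By Lemma \ref{L.key} and \eqref{xw}, $\eps_m(P)=0$ for $m<k$ and
\begin{equation}\label{res}
\eps_k(P)=\Res_{x=0}\,\Ev_k(p(c)u)\frac{dx}{x^{d+1}}=-\frac92\Big(\Res_{w=1}\,q^{-T}p\,\varphi\,dw\Big)\gamma,\qquad \varphi=\chi^j\eta^{a-1}.
\end{equation}
We need a $p$ for which the residue is nonzero. If there is none, Lemma \ref{L.res} gives a polynomial $f$ of weight $j$ with $\varphi\equiv f$ modulo $(w-1)^T$. Note that $\varphi(1)=1$ and $\varphi'(1)=\frac56j+1-a$.

If $j=0$, then $f=1$. So $a=1$ and $(a,b)=(1,K-1)$, which is excluded.

If $j=1$, then $f=w$. So $a=5/6$, which is impossible.

Let $j\ge2$. Up to a constant factor,
\[
\varphi=(1+2w)^{2j-3+3a}\,(2w-1)^{1-a}\,(1+w)^{2-j-2a}.
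\]
The exponents add up to $j$, so $f'-f\varphi'/\varphi=O(w^{j-2})$ at infinity. Therefore
\[
(1+w)(4w^2-1)\big(f'-f\varphi'/\varphi\big)
\]
is a polynomial of degree at most $j+1$. It vanishes at $w=1$ to order at least $T-1\ge2j>j+1$, so it is zero. Then $\varphi=f$ has no pole at $w=-1$, which forces $j=2$ and $a=0$. This is the excluded type $(0,K-2)$.
\end{proof}

\begin{rem}
The constant $2/3$ in Theorem \ref{T.spin} cannot be lowered, even if one only asks that $\II_0^d$ be the kernel of the pairing. Suppose $d/g$ tends to a limit in $(1/2,2/3)$. By the standard asymptotics for partitions, $\log\dim\PP_0^d\sim\pi\sqrt{2d/3}$, while $\log\dim\II_0^d\le(\frac{2\pi}3+o(1))\sqrt{3d-g}$. So both $\dim\II_0^d$ and $\dim\PP_0^{g-2-d}$ are $o(\dim\PP_0^d)$.
\end{rem}

\subsection{Proof of Theorem \ref{T.main}}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. If (c) holds, then by Deligne's theory of weights $P$ is a sum of pushforwards of cohomology classes under the gluing maps, and (d) follows. So it suffices to prove, in the stated range, the assertion
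\[
S(n,d):\qquad\mbox{the pairing between $\PP_n^d/\BB_n^d$ and $J_n^{\,g-2+n-d}$ is perfect.}
\]
Theorem \ref{T.spin} gives $S(n,d)$ for $d>2g/3$.

Let $\pi^*:\PP_{n-1}\to\PP_n$ be the injective ring homomorphism with $\psi_i\mapsto\psi_i$ and $\kappa_k\mapsto\kappa_k-\psi_n^k$. It agrees with the geometric pullback up to tautological boundary classes that are killed by $\psi_n$. In particular it maps $\BB_{n-1}^d$ into $\BB_n^d$.

We claim that $S(1,d+1)$ implies $S(0,d)$. We have $\PP_1=(\pi^*\PP_0)[\psi_1]$, and the pushforward $\pi_*$ is the $\PP_0$-linear map with $1\mapsto 0$ and $\psi_1^{k+1}\mapsto\kappa_k$. It sends $\BB_1^{d+1}$ into $\BB_0^d$, because $\M_{g,1}$ is the full preimage of $\M_g$. If $F$ is a linear form on $\PP_0^d/\BB_0^d$, then $F\circ\pi_*=\langle\,\cdot\,,Q\rangle$ for some $Q$. Hence
\[
(2g-2)F(P)=F\big(\pi_*(\psi_1\pi^*P)\big)=\langle P,\pi_*(\psi_1Q)\rangle .
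\]
Conversely, if $Q\in\PP_0^{g-2-d}$ is nonzero, then $\langle\pi_*P',Q\rangle=\langle P',\pi^*Q\rangle\ne0$ for some $P'$. This proves the claim.

It therefore remains to prove $S(n,d)$ when $3d=2g$, that is, when $d=2K$. We use induction on $n$. The case $n=0$ follows from the claim and Theorem \ref{T.spin}.

For $n\ge1$ define $\Pi:\PP_n\to\PP_{n-1}$ by $z_n^a\mapsto\xi_a$. By \eqref{ident}, $(N-1)\Pi(P)$ represents $\pi_*(\psi_nP)$. In the same coordinates,
\[
\pi^*=-\frac1{N-1}\sum_az_n^a\frac{\partial}{\partial\xi_a}.
\]
Indeed, this operator sends $1$ to $1$, commutes with the $\psi_i$, and intertwines $\kappa_k$ with $\kappa_k-\psi_n^k$. Euler's identity then gives $\Pi\pi^*=\mathrm{id}$.

Let $G'$ be the space $G$ for $n-1$ points. Under $\eps$, the map $\Pi$ corresponds to the map $G\to G'$ that replaces $e_l$ by $t_l$ in the last factor. The kernel of the latter is
\[
G^\circ=\bigoplus_{l\ne0}G'\,\bar e_l,\qquad \bar e_l=e_l-t_le_0 .
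\]

By Proposition \ref{P.deep} and Lemma \ref{L.hodge}, no nonzero $Q$ pairs to zero with all of $\PP_n^d$. Now let $F$ be a linear form on $\PP_n^d/\BB_n^d$. We must show that it is of the form $\langle\,\cdot\,,Q\rangle$. By Proposition \ref{P.deep} we can view $F$ as a form on $G_{\le K}$. After subtracting an integral we may assume that $F(\HH)=0$. Proposition \ref{P.edge} below shows that $F$ vanishes on $G^\circ_{\le K}$, and hence on $\ker\Pi$. Therefore $F=(F\pi^*)\circ\Pi$. The form $F\pi^*$ vanishes on $\BB_{n-1}^d$, so by induction it is the pairing with some $Q'\in J_{n-1}$. Then $F$ is the pairing with $\psi_n\pi^*Q'/(N-1)\in J_n$. \qed

\begin{prop}\label{P.edge}
Let $d=2K$ and $n\ge1$. A linear form $F$ on $G_{\le K}$ that vanishes on $\HH$ and on $\eps(\II_n^d)$ also vanishes on $G^\circ_{\le K}$.
\end{prop}

\begin{proof}
On $\NN_n$, the map $\Pi$ replaces $h_j$ by $y_j$ in the last factor, where $y_0=1$. It sends $v_0$ to $1$ and kills $v_j$ for $j>0$. So the $\si(b_\alpha)$ with $j_n>0$ form a basis of $G^\circ$. Consequently every element of $G_k^\circ$ is the symbol of some $u\in\NN_n(2k,k)$ with $\Pi u=0$. For such $u$, the relations in the proof of Proposition \ref{P.symbols} satisfy $\eps(P)\in G^\circ$. By descending induction on depth, it is therefore enough to prove that $F(G_K^\circ)=0$.

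Put $\tau=F\circ(\sa-1)$ on $G_K$. Since $F(G_{1,K-1})=0$, the forms $F$ and $\tau$ vanish on the same $\sa$-invariant subspaces.

Let $O\subset G$ be the span of the $\si(b_\alpha)$ for which $\alpha$ has an odd entry, and define $O'\subset G'$ in the same way. For such $\alpha$ we have $|\alpha|<2\delta(\alpha)$. So each element of $O\cap G_K$ is the symbol of some $u\in\NN_n(2K-1,K)$. The element $cu$ has weight $3K-1=3d-g-1$. As in \eqref{res},
\[
\eps([cu]_d)=-\tfrac92\Res_{w=1}\,q^{-2}w\,\eta^{\sa-1}\si(u)\,dw=\tfrac29(\sa-1)\si(u).
\]
Hence $\tau$ vanishes on $O\cap G_K$.

We prove by induction on $i\ge1$ that $\tau$ vanishes on $G'_{K-i}\,\bar e_{\pm i}$. Thus we may assume that $\tau$ and $F$ vanish on
\[
\Lambda=\sum_{0<|l|<i}G'_{K-|l|}\,\bar e_l .
\]
By \eqref{odd} and its counterpart for the $u_{2m-1}$, all negative indices can be eliminated modulo $O'$. That is, $G'=O'+\bigoplus_bG'_{0,b}$. Since $O'\bar e_l\subset O$, it suffices to show that $\tau_\pm=\tau(\gamma\bar e_{\pm i})$ is zero for $\gamma\in G'_{0,K-i}$. The element $\gamma\,\si(v_{2i-1})$ lies in $O\cap G^\circ$, so \eqref{odd} gives
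\begin{equation}\label{tau}
\tau_+=C_i\,\tau_- .
\end{equation}
If $i=1$, then $\sa-1$ kills $\gamma\bar e_{-1}$, and so $\tau_-=\tau_+=0$.

Let $i\ge2$. Choose $u\in\NN_{n-1}(2K-2i,K-i)$ with $\si(u)=\gamma$. Choose $v\in\NN_1(2i-2,i-1)$ with $\Pi v=0$ and $\si(v)=\bar e_{i-1}$. In the notation of Lemma \ref{L.linear}, $v^{(i-1)}=1$ and $f_v$ vanishes at the $2i-2$ integers $1-i,\dots,i-2$. This determines $f_v$, and we find
\begin{equation}\label{sub}
v^{(i)}=\frac{2i-1}{3i-3/2}=\frac23,\qquad
v^{(-i)}=\frac{(3/2)_{3i-3}}{(3/2)_{i-2}}=\frac{2\,C_i}{3(6i-1)}.
\end{equation}
By Lemma \ref{L.key}, the coefficients of the monomials $e_{\pm i}$ in $\ev_i(v)$ are constant multiples of $q^{2i-2}w$. The monomials $e_{-m}$ with $0<m<i$ do not occur in $\ev(v)$, so the terms $f_{lm}$ of \eqref{frames} do not affect the coefficient of $e_{-i}$ in $\Ev_i(v)$. Comparing leading terms at $x=0$ shows that the two constants are $v^{(\pm i)}$. Multiplying out, and using $\Pi v=0$, we get modulo $\Lambda[[x]]$
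\[
(\Ev_{K-1}+\Ev_K)\big(p(c)uv\big)\equiv p(w)\,q^{2K-2}\chi^{g-1-K}\,\gamma\,\Big(\chi\,\bar e_{i-1}+w\,v^{(i)}\bar e_i+w\,\eta^i\,v^{(-i)}\bar e_{-i}\Big).
\]
There are no terms of smaller depth.

If $p$ has weight 2, then $[p(c)uv]_d\in\II_n^d$. Take the coefficient of $x^d$ as in \eqref{res}, apply $F$, and use Lemma \ref{L.res} with $T=3$ and $j=1$. After division by $w$ we find that
\begin{equation}\label{const}
F(\gamma\bar e_{i-1})\,\frac{\chi}{w\eta}+v^{(i)}F(\gamma\bar e_i)\,\eta^{-1}+v^{(-i)}F(\gamma\bar e_{-i})\,\eta^{i-1}
\end{equation}
is constant modulo $(w-1)^3$. Here $F(\gamma\bar e_i)=-\tau_+$ and $F(\gamma\bar e_{-i})=\tau_-/(i-1)$.

Use $\ell=\log\eta$ as a local coordinate. With $s=1-w$ we have, modulo $s^3$,
\[
\ell\equiv s+\tfrac{19}{12}s^2,\qquad \log(\chi/w)\equiv\tfrac16s+\tfrac{13}{72}s^2\equiv\tfrac16\ell-\tfrac1{12}\ell^2 .
\]
By \eqref{tau} and \eqref{sub}, the nonconstant part of \eqref{const} modulo $\ell^3$ is therefore
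\[
-\frac56\,F(\gamma\bar e_{i-1})\Big(\ell-\frac{19}{60}\ell^2\Big)+\frac{4i}{6i-1}\,\tau_+\Big(\ell-\frac5{12}\ell^2\Big).
\]
This must vanish, and $\frac{19}{60}\ne\frac5{12}$. So $\tau_+=0$, and $\tau_-=0$ by \eqref{tau}.
\end{proof}

\medskip

Our last result shows how little room is left in the range of Theorem \ref{T.main}.

\begin{prop}\label{P.sharp}
Let $d\ge0$. The pairing \eqref{pair} is not perfect in any of the following cases:
\[
n=0\mbox{ and }3d<2g-6;\qquad n=1\mbox{ and }3d<2g-3;\qquad n\ge2\mbox{ and }3d<2g-1 .
\]
\end{prop}

\begin{proof}
In each case we find a nonzero $Q\in J_n^{\,g-2+n-d}$ with $Q\la_g\la_{g-1}=0$. Note that the nonconstant coefficients of $h_0$ are positive and those of $h_1$ are negative.

Let $n\le1$ and $k=g-2+n-d$. Then $s=3k-g-1\ge0$, so $Q=[c^s]_k\in\II_0^k$. The coefficient of $\xi_0^{-N-1}\xi_k$ in $\xi(h_0)^{-N-s}\xi(h_1)^s$ is negative, so $Q\ne0$. Use $Q$ for $n=0$ and $\pi^*Q$ for $n=1$.

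Let $n=2$. Then $s=3K-g-2\ge0$, so
\[
Q=\big[c^s(h_0\otimes h_1-h_1\otimes h_0)\big]_K\in\II_2^K .
\]
The coefficient of $\xi_0^{-N}z_1^K$ in $Q$ is positive, so $Q\ne0$. Exchanging the two points changes the sign of $Q$, so $Q\in(\psi_1,\psi_2)=J_2$. The space $\M_{g,2}^{rt}$ of curves with rational tails is the union of $\M_{g,2}$ and one divisor, on which the exchange acts trivially. As $Q$ vanishes on $\M_{g,2}$, its class on $\M_{g,2}^{rt}$ comes from that divisor. It is thus both invariant and anti-invariant, hence zero. The class $\la_g\la_{g-1}$ vanishes on the complement of $\M_{g,2}^{rt}$, so $Q\la_g\la_{g-1}=0$.

For $n>2$, apply the injective maps $Q\mapsto\psi_m\pi^*Q$ from $J_{m-1}$ to $J_m$ for $m=3,\dots,n$.
\end{proof}

\end{document}
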